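\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cY}{\mathcal Y}

\title{Optimal Sparsifiers for $L_p$ Sums of Convex Bodies\\ and Powers of Seminorms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Basu, Brakensiek, Chen, Putterman, Reis and Zhang recently proved that a Minkowski sum of symmetric convex bodies in $\R^n$, or equivalently a sum of seminorms, has a $(1\pm\eps)$ sparsifier with $O(n/\eps^2)$ terms. We extend their theorem to sums of $p$-th powers of seminorms for every fixed $p>0$. We show that
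\[
O(n/\eps^2)\ \text{ terms suffice for } p\le1,\qquad O(n^{(p+1)/2}/\eps^2)\ \text{ terms suffice for } p\ge1,
\]
and that both bounds are optimal. The lower bound gives a negative answer to a question of Jambulapati, Lee, Liu and Sidford (FOCS 2023).

Our method for $p<1$ also yields spectral hypergraph sparsifiers of linear size. They have $O(n\eps^{-2}\log^3(2/\eps))$ hyperedges, where the best previous bound was $O(n\eps^{-2}\log n)$.
\end{abstract}

\section{Introduction}

A sparsifier replaces a long sum of nonnegative functions by a short reweighted subsum that is nearly equal to it at every input. Random sampling produces sparsifiers for graph cuts \cite{BK96}, for subspaces of $L_1$ \cite{Tal90} and for sums of seminorms \cite{JLLS23}, at the price of logarithmic factors in the dimension. Batson, Spielman and Srivastava \cite{BSS12} removed the logarithm for quadratic forms, and Reis and Rothvoss \cite{RR26} removed it for subspaces of $L_1$. Building on the latter work, Basu, Brakensiek, Chen, Putterman, Reis and Zhang \cite{BBCPRZ26} showed that every sum of seminorms on $\R^n$ has a sparsifier with $O(n/\eps^2)$ terms.

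Many objectives, including the spectral energy of a hypergraph, are sums of \emph{powers} $\sum_if_i(x)^p$ of seminorms. When each $f_i$ has the form $|\ip{a_i,x}|$, much is known. Dai and Kosov obtained size $O(n/\eps^2)$ for $1<p<2$ \cite{DK26a} and size $O(n\eps^{-2/p}\log^{1/p}(2/\eps))$ for $p<1$ \cite{DK26b}. For $p>2$ the dependence on $n$ is $n^{p/2}$ up to logarithms \cite{BLM89}.

For general seminorms, Jambulapati, Lee, Liu and Sidford \cite{JLLS23} proved the bound $\widetilde O(n^{\max(1,p/2)}/\eps^2)$ for $p\ge1$ under a uniform smoothness assumption, and asked whether the assumption can be dropped. Without it, their results give $\widetilde O(n^{2-1/p}/\eps^2)$ for $1\le p\le2$ and, through John's theorem, $\widetilde O(n^p/\eps^2)$ for $p>2$. In this work we find the correct size for every $p$.

\subsection{Our Results}

Fix $p>0$ and seminorms $f_1,\dots,f_m$ on $\R^n$. An \emph{$\eps$-sparsifier} is a vector $\lambda\in\R^m_{\ge0}$ such that
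\[
(1-\eps)\sum_{i=1}^m f_i(x)^p\le\sum_{i=1}^m\lambda_if_i(x)^p\le(1+\eps)\sum_{i=1}^m f_i(x)^p\qquad\text{for all }x\in\R^n.
\]
Its \emph{size} is the number of nonzero weights. All implicit constants in this paper depend only on $p$.

\begin{theorem}[Sparsifying Sums of Powers of Seminorms]\label{thm:main}
For every $p>0$ and $0<\eps<1$, every finite family of seminorms on $\R^n$ has an $\eps$-sparsifier of size $O(n^{\max(1,(p+1)/2)}/\eps^2)$.
\end{theorem}

The case $p=1$ is the main theorem of \cite{BBCPRZ26}. We quote it and prove all other cases. For $1<p<2$ and for $p>2$ the exponent of $n$ is smaller than the one known before, and at $p=2$ all logarithms are removed. For $p<1$ the dependence on $\eps$ improves on \cite{DK26b} even when $f_i=|\ip{a_i,\cdot}|$. The bound cannot be improved for any $p$.

\begin{theorem}[Matching Lower Bound]\label{thm:lower}
For every $p>0$ there are $n_p,\eps_p>0$ with the following property. If $n\ge n_p$ and $e^{-\sqrt n/400}\le\eps\le\eps_p$, then some family of seminorms on $\R^n$ has only $\eps$-sparsifiers of size $\Omega(n^{\max(1,(p+1)/2)}/\eps^2)$.
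\end{theorem}

Thus linear size is possible exactly when $p\le1$, and the smoothness assumption of \cite{JLLS23} cannot be dropped for any $p>1$.

\paragraph{Sparsifying $L_p$ Sums of Convex Bodies}
For $p\ge1$, Firey's $L_p$ sum \cite{Fir62} of symmetric compact convex sets $C_1,\dots,C_m$ is the set $C$ whose support function satisfies $h_C^p=\sum_ih_{C_i}^p$. For $p=1$ this is the Minkowski sum. Theorem~\ref{thm:main} gives an $L_p$ sum $C'$ of dilates of $O(n^{(p+1)/2}/\eps^2)$ of the sets $C_i$ with $(1-\eps)C\subseteq C'\subseteq(1+\eps)C$.

\paragraph{Sparsifying Hypergraphs}
For a hyperedge $e\subseteq V$, put $\osc_e(x)=\max_{u,v\in e}|x_u-x_v|$. The \emph{$p$-energy} of a weighted hypergraph $(V,E,w)$ is $\sum_ew_e\osc_e(x)^p$. Preserving it for $p=1$ is cut sparsification, for which \cite{BBCPRZ26} gives size $O(n/\eps^2)$. Preserving it for $p=2$ is spectral sparsification \cite{SY19}, which also preserves cuts. After the works \cite{KKTY21,Lee23,JLS23}, the best spectral bound is $O(n\eps^{-2}\log n)$, due to Liu and Zhang \cite{LZ26}, who ask whether $O(n/\eps^2)$ is possible. Although Theorem~\ref{thm:lower} rules out linear size for general sums of squares, hypergraphs do admit it.

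\begin{theorem}\label{thm:hyper}
Let $p\ge1$ and $0<\eps<1$. The $p$-energy of any weighted hypergraph on $n$ vertices has an $\eps$-sparsifier of size
\[
O(n\eps^{-2})\ \text{ if }p<2,\qquad O(n\eps^{-2}\log^3(2/\eps))\ \text{ if }p=2,\qquad O(n\eps^{-p}\log(2/\eps))\ \text{ if }p>2.
\]
\end{theorem}

For $p=2$ this is linear in $n$, but it falls short of the bound requested in \cite{LZ26} by the factor $\log^3(2/\eps)$. Our results are existential, and our constants in Theorem~\ref{thm:main} are not uniform as $p\to1$.

\subsection{Technical Overview}

As in \cite{RR26,BBCPRZ26}, we repeatedly find a partial coloring that deletes a quarter of the terms. Those papers derive it from a one-sided volume bound for Minkowski differences. We use two other arguments.

\paragraph{Entropy Bounds for $p>1$}
We follow the chaining approach of \cite{JLLS23}, whose covering estimates need a smooth norm. Our observation is that a packing of $e^d$ points is witnessed by $e^{O(d)}$ linear functionals. Restricted to those functionals, every seminorm is equivalent to an $\ell_r$ norm with $r=O(d)$, which is smooth. A variational argument finds one log-concave measure that works for all such restrictions. This improves the covering estimate for $d\le\sqrt n$, and the chaining sum then decays geometrically on both sides of $d=\sqrt n$.

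\paragraph{Sketching for $p<1$ and for Hypergraphs}
By duality, a partial coloring exists if, for every measure $\mu$, the $m$ numbers $\int f_i^p\,d\mu$ can be approximated from $O(m)$ bits. Covering and compression arguments of this kind were used in matrix discrepancy \cite{DJR22,HRS22}. We turn $\mu$ into a Poisson process, in the spirit of precision sampling \cite{AKO11}, and it remains to estimate the maximum of each $f_i$ over its points. For $p<1$ we add up the points in random groups and quantize the sums. For hypergraphs we store the large differences along the edges of a Thorup--Zwick emulator \cite{TZ06}, labelled by short hashes. Multilevel Monte Carlo \cite{Gil08} then reduces the dependence on $\eps$.

\subsection{Organization}

Section~\ref{sec:prelim} collects our tools. Section~\ref{sec:big} treats $p>1$. Section~\ref{sec:sketch} turns sketches into partial colorings, and Section~\ref{sec:small} applies this to $p<1$. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:hyper} treats hypergraphs.

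\section{Preliminaries}\label{sec:prelim}

We write $X\lesssim Y$ for $X=O(Y)$. Each seminorm $f$ has the form $f(x)=\max_{a\in C_f}\ip{a,x}$ for a symmetric compact convex set $C_f$. In Sections~\ref{sec:big} and~\ref{sec:small} we pass to a quotient space and assume that $\sum_if_i$ is a norm.

\subsection{Partial Colorings}

A \emph{partial coloring with error $\eta$} is a vector $z\in[-1,1]^m$ that has at least $m/4$ entries equal to $-1$ and satisfies $|\sum_iz_if_i(x)^p|\le\eta\sum_if_i(x)^p$ for all $x$. The next lemma is the iteration used in \cite{RR26,BBCPRZ26}.

\begin{lemma}\label{lem:iterate}
Let $\mathcal F$ be a class of seminorms closed under positive scaling, and let $A=O(1)$. Let $M(1),M(2),\dots$ increase to infinity with $M(L+1)\le AM(L)$. Suppose that every family of $m\ge M(L)$ members of $\mathcal F$ has a partial coloring with error $A2^{-L}$. Then every finite family in $\mathcal F$ has an $\eps$-sparsifier of size at most $M(L_0)$, where $L_0=\log_2(1/\eps)+O(1)$.
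\end{lemma}

\begin{proof}
While $m\ge M(L_0)$ terms remain, take the largest $L$ with $M(L)\le m$ and a corresponding coloring $z$. Replace $f_i$ by $(1+z_i)^{1/p}f_i$ and delete the zero terms. Each round removes a quarter of the terms, so each $L$ is used $O(1)$ times. The errors therefore sum to $O(2^{-L_0})$, which we make at most $\eps/2$. The sum then changes in total by a factor in $[1-\eps/2,e^{\eps/2}]\subseteq[1-\eps,1+\eps]$.
\end{proof}

\begin{fact}[{\cite[Theorem 7]{RR26}}]\label{fact:RR}
For every $c>0$ there is $c'>0$ such that the following holds. If $Q\subseteq[-1,1]^m$ is a symmetric convex body with $\Vol(Q)\ge c^m$, then $c'Q\cap[-1,1]^m$ contains a point with at least $m/2$ entries in $\{-1,1\}$.
\end{fact}

\begin{fact}[Bourgain--Milman \cite{BM87}]\label{fact:BM}
There is a universal $c>0$ such that $\Vol(Q)\Vol(Q^\circ)\ge c^m/m!$ for every symmetric convex body $Q\subseteq\R^m$.
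\end{fact}

\begin{fact}[Dudley; see \cite{AGM15}]\label{fact:dudley}
Let $S$ be a bounded subset of Euclidean space with $0\in S$, and let $N(S,u)$ be its covering number at radius $u$. For uniformly random signs $\sigma$, we have $\E\sup_{v\in S}|\ip{\sigma,v}|\lesssim\int_0^\infty\sqrt{\log N(S,u)}\,du$.
\end{fact}

\subsection{Log-Concave Measures}

\begin{fact}\label{fact:lc}
Let $Z$ be a symmetric log-concave vector in $\R^n$, let $f$ be a seminorm, and let $q\ge1$. Then
\begin{enumerate}
\item[(1)] $(\E f(Z)^q)^{1/q}\lesssim q\,\E f(Z)$;
\item[(2)] $(\E f(Z)^q)^{1/q}\lesssim\E f(Z)+q\sqrt{\log(2n)}\,\max_{a\in C_f}\E|\ip{a,Z}|$.
\end{enumerate}
\end{fact}

Part (1) is Borell's lemma \cite{AGM15}. Part (2) is the exponential concentration of Lipschitz functions \cite{GM83} with Klartag's bound on the KLS constant \cite{Kla23}. Indeed, in isotropic position the Lipschitz constant of $f$ is $\max_{a\in C_f}(\E\ip{a,Z}^2)^{1/2}$, and (1) compares this with the first moment.

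The second part of the next lemma is the shift argument behind the dual Sudakov inequality, in the form used in \cite{JLLS23}. For a function $\psi$, write
\[
\partial^2_x\psi=\sup_z\Big[\tfrac12\big(\psi(z+x)+\psi(z-x)\big)-\psi(z)\Big].
\]

\begin{lemma}\label{lem:shift}
Let $\psi:\R^n\to\R$ be even and convex with $\psi(0)=0$, and let $Z$ have density proportional to $e^{-\psi}$.
\begin{enumerate}
\item[(1)] $\E\psi(Z)\le n$.
\item[(2)] Let $P$ be a set whose points are at pairwise distance greater than $2R$ in a seminorm $\|\cdot\|$. If $\partial_x^2\psi\le\Lambda$ for all $x\in P$, then $|P|\cdot\Pr[\|Z\|\le R]\le e^\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\ge1$ we have $\psi(tz)\ge t\psi(z)$, so $\E e^{-(t-1)\psi(Z)}\ge t^{-n}$. Differentiating at $t=1$ gives (1). For (2), let $W=\{z:\|z\|\le R\}$. The sets $x+W$ with $x\in P$ are disjoint. By symmetry and the AM--GM inequality,
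\[
\int_{x+W}e^{-\psi}=\int_W\tfrac12\big(e^{-\psi(z+x)}+e^{-\psi(z-x)}\big)\,dz\ge e^{-\Lambda}\int_We^{-\psi}.\qedhere
\]
\end{proof}

\section{Building Sparsifiers for $p>1$}\label{sec:big}

In this section $p>1$, $s=\min(p,2)$ and $q=4+\log n$. Put $C_i=C_{f_i}$ and, for $I\subseteq[m]$,
\[
B=\Big\{x:\frac1m\sum_{i=1}^mf_i(x)^p\le1\Big\},\qquad \|x\|_I=\Big(\frac1m\sum_{i\in I}f_i(x)^q\Big)^{1/q}.
\]
By Jensen's inequality, $\frac1m\sum_if_i(x)^t\le1$ whenever $x\in B$ and $0<t\le p$.

\subsection{An Entropy Lemma}

\begin{lemma}\label{lem:entropy}
Let $d\ge1$, $t\in\{1,s\}$ and $0<\theta<1$. There is $I\subseteq[m]$ with $|I|\ge(1-\theta)m$ such that $B$ contains an $R$-net for $\|\cdot\|_I$ with at most $2e^d$ points, where
\[
R\lesssim\theta^{-1}\Big((nd^{t-2})^{1/t}+q^{3/2}(n/d)^{1/s}\Big).
\]
\end{lemma}

\begin{proof}
Let $r=4d$. Call a nonempty set $S\subseteq C_i$ \emph{small} if $|S|\le e^r$. For such $S$ put
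\[
f_S(z)=\max_{a\in S}|\ip{a,z}|,\qquad N_S(z)=\Big(\sum_{a\in S}|\ip{a,z}|^r\Big)^{1/r}.
\]
Then $f_S\le N_S\le e f_i$.

We first show that $N=N_S$ satisfies $\partial_x^2N^t\le4r^{t-1}N(x)^t$. The smoothness inequality for $\ell_r$ \cite{BCL94} gives $\partial_x^2N^2\le rN(x)^2$. If $N(z)>rN(x)$, concavity of $u\mapsto u^{t/2}$ yields
\[
\tfrac12\big(N(z+x)^t+N(z-x)^t\big)\le\big(N(z)^2+rN(x)^2\big)^{t/2}\le N(z)^t+r^{t-1}N(x)^t.
\]
If $N(z)\le rN(x)$, the left side is at most $(N(z)+N(x))^t\le N(z)^t+t(r+1)^{t-1}N(x)^t$. This proves the claim.

Let $\mathcal G_i$ be the closed convex hull of the functions $N_S^t$ with $S\subseteq C_i$ small. Let $\mathcal H_i$ be the closed convex hull of the functions $|\ip{a,\cdot}|^s$ with $a\in C_i$. Closures are taken under locally uniform convergence, so both sets are compact by Arzel\`a--Ascoli. For $g\in\mathcal G_i$ and $h\in\mathcal H_i$ we have $\partial_x^2g\le119\,d^{t-1}f_i(x)^t$ and $\partial_x^2h\le f_i(x)^s$. Hence every function
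\[
\psi=\frac1{120m}\sum_{i=1}^m\big(d^{2-t}g_i+d\,h_i\big),\qquad g_i\in\mathcal G_i,\quad h_i\in\mathcal H_i,
\]
satisfies $\partial_x^2\psi\le d$ for all $x\in B$.

Choose the $g_i$ and $h_i$ to minimize $\int e^{-\psi}$. The integral is finite for some choice, because the sets $C_i$ together span $\R^n$. The minimum is attained by Fatou's lemma. Let $Z$ have density proportional to $e^{-\psi}$. Moving $g_i$ towards any $g\in\mathcal G_i$ cannot decrease the integral, so differentiation gives $\E g(Z)\le\E g_i(Z)$. Likewise $\E h(Z)\le\E h_i(Z)$ for all $h\in\mathcal H_i$.

By Lemma~\ref{lem:shift}(1) and Markov's inequality, the set $I$ of indices with $d^{2-t}\E g_i(Z)+d\,\E h_i(Z)\le120n/\theta$ has size at least $(1-\theta)m$. For $i\in I$, every small $S\subseteq C_i$ and every $a\in C_i$ satisfy
\[
\E f_S(Z)\le(120nd^{t-2}/\theta)^{1/t},\qquad \E|\ip{a,Z}|\le(120n/(d\theta))^{1/s}.
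\]
By Fact~\ref{fact:lc}(2), we can choose $R$ as in the statement so that $(\E f_S(Z)^q)^{1/q}\le R/4$ for all these $S$.

Suppose that $P\subseteq B$ has pairwise $\|\cdot\|_I$-distances greater than $R$ and that $2e^d<|P|\le3e^d$. For each $i\in I$ and each pair $\{x,y\}\subseteq P$, choose $a\in C_i$ with $|\ip{a,x-y}|=f_i(x-y)$. For fixed $i$ these functionals form a small set $S_i$, since $\binom{|P|}2\le e^{4d}$. The seminorm $\|z\|'=(\frac1m\sum_{i\in I}f_{S_i}(z)^q)^{1/q}$ agrees with $\|\cdot\|_I$ on $P-P$. Moreover $\Pr[\|Z\|'\le R/2]\ge1/2$ by Markov's inequality. Lemma~\ref{lem:shift}(2) now gives $|P|\le2e^d$, a contradiction. A maximal separated subset of $B$ is therefore the required net.
\end{proof}

\subsection{The Partial Coloring}

\begin{lemma}\label{lem:color}
For $p>1$, any $m$ seminorms on $\R^n$ have a partial coloring with error $O\big(\sqrt{n^{(p+1)/2}/m}\big)$.
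\end{lemma}

\begin{proof}
We first select a set $I$ of indices. By John's theorem \cite{AGM15} there are points $x_j\in B$ and weights $c_j\ge0$ with $\sum_jc_j=n$ such that $\ip{a,x}^2\le\sum_jc_j\ip{a,x_j}^2$ for all $a\in\R^n$ and $x\in B$. So $m_i=\max_Bf_i$ satisfies $m_i^2\le m_i^{2-s}\sum_jc_jf_i(x_j)^s$, which gives $\frac1m\sum_im_i^s\le n$. Discard the at most $m/4$ indices with $m_i>R_0:=(4n)^{1/s}$.

Let $d$ range over the powers of two in $[1,n]$. Put $\gamma=(s-1)/8$ and $\kappa_d=\max(d/\sqrt n,\sqrt n/d)\le\sqrt n$. Apply Lemma~\ref{lem:entropy} with $t=s$ if $d\le\sqrt n$ and with $t=1$ otherwise. Use $\theta=c\kappa_d^{-\gamma}$, where $c$ is small enough that these values sum to at most $1/4$. The resulting radii $R_d$ satisfy
\begin{equation}\label{eq:radii}
dR_d^s\lesssim\kappa_d^{2\gamma}\big(n^{(s+1)/2}\kappa_d^{-8\gamma}+nq^3\big)\lesssim n^{(s+1)/2}\kappa_d^{-2\gamma}.
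\end{equation}
The last step uses $nq^3\lesssim n^{1+2\gamma}\le n^{(s+1)/2}\kappa_d^{-4\gamma}$. Let $I$ consist of the indices that survive all these selections, so that $|I|\ge m/2$.

Let $\rho(x,y)^2=\frac1m\sum_{i\in I}(f_i(x)^p-f_i(y)^p)^2$. For $x,y\in B$ and $i\in I$, put $\delta_i=f_i(x-y)$ and $M_i=f_i(x)+f_i(y)$. Then $\delta_i\le M_i\le2R_0$ and $\frac1m\sum_{i\in I}M_i^p\le2^p$. Hence
\begin{align*}
\rho(x,y)^2&\le\frac{p^2}m\sum_{i\in I}\delta_i^2M_i^{2p-2}\lesssim\frac{R_0^{p-s}}m\sum_{i\in I}\delta_i^sM_i^p\\
&\lesssim R_0^{p-s}R_0^{ps/q}\|x-y\|_I^s\lesssim n^{(p-s)/2}\|x-y\|_I^s.
\end{align*}
The third inequality is H\"older's with exponent $q/s$. The fourth uses $R_0^{s/q}\le e$, and the fact that $s=2$ whenever $p>s$.

So $B$ is covered by $2e^d$ balls of $\rho$-radius $u_d$, which we may take to be a constant multiple of $(n^{(p-s)/2}R_d^s)^{1/2}$. By \eqref{eq:radii}, $\sqrt d\,u_d\lesssim n^{(p+1)/4}\kappa_d^{-\gamma}$. The $\rho$-diameter of $B$ is $O(R_0^{p/2})=O(n^{(p+1)/4})$. Let $d_*$ be the largest value of $d$. For $u<u_{d_*}$, refine its net by the usual volume bound for the seminorm $\|\cdot\|_I$. This bounds the logarithm of the covering number at radius $u$ by $O(n\log(eu_{d_*}/u))$. Fact~\ref{fact:dudley} now gives
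\[
\E\sup_{x\in B}\Big|\frac1{\sqrt m}\sum_{i\in I}\sigma_if_i(x)^p\Big|\lesssim R_0^{p/2}+\sum_d\sqrt d\,u_d+\sqrt n\,u_{d_*}\lesssim n^{(p+1)/4}.
\]
Fix signs that attain this bound. After negating them if necessary, at least half of them equal $-1$. Extending them by zero outside $I$ gives the coloring.
\end{proof}

Lemma~\ref{lem:iterate} with $M(L)=4^Ln^{(p+1)/2}$ proves Theorem~\ref{thm:main} for $p>1$.

\section{From Sketches to Partial Colorings}\label{sec:sketch}

Let $\mu$ be a finitely supported nonnegative measure on $\R^n$, and write $\mu(f^p)=\int f^p\,d\mu$. Take a Poisson process of pairs $(x,t)\in\R^n\times(0,\infty)$ with intensity $\mu\otimes dt$. Let $\cY$ be the collection of points $y=t^{-1/p}x$. For every seminorm $f$ and every $\tau>0$,
\begin{equation}\label{eq:poisson}
\#\{y\in\cY:f(y)>\tau\}\ \text{ is Poisson with mean }\mu(f^p)/\tau^p.
\end{equation}

\begin{definition}\label{def:sketch}
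The family $f_1,\dots,f_m$ is \emph{$(N,a)$-sketchable} if for every $b\in\R_{>0}^m$ there is $\beta\ge b$ with $\sum_i\beta_i\le2\sum_ib_i$ for which the following holds. Put
\[
P_i=\min\Big(1,\ \beta_i^{-1/p}\max_{y\in\cY}f_i(y)\Big).
\]
For every $0<\delta\le1/2$ there is a randomized encoding of $\cY$ in a prefix-free binary code, together with a deterministic decoder that outputs numbers $\widehat P_i$. Neither depends on $\mu$. Whenever $\mu(f_i^p)\le b_i$ for all $i$, the expected message length is at most $N\delta^{-a}\log_2(1/\delta)$, and
\[
\sum_i\beta_i\,\E(\widehat P_i-P_i)^2\lesssim\delta^2\sum_i\beta_i.
\]
\end{definition}

\begin{lemma}\label{lem:sketch}
Let $a>0$ depend only on $p$, and let
\[
M(L)=N4^L\ \text{ if }a<2,\qquad M(L)=N4^LL^3\ \text{ if }a=2,\qquad M(L)=N2^{aL}L\ \text{ if }a>2.
\]
Every $(N,a)$-sketchable family with $m\ge M(L)$ has a partial coloring with error $O(2^{-L})$.
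\end{lemma}

\begin{proof}
Let $T\subseteq\R^m$ be the convex set of vectors $v=(\mu(f_i^p))_i$ with $\sum_iv_i\le m$. We first cover $T$ by $e^{O(m)}$ translates of $\eta mB_1^m$, where $\eta=O(2^{-L})$ and $B_1^m$ is the unit ball of $\ell_1$.

Fix $v\in T$, coming from a measure $\mu$, and put $b_i=\lfloor v_i\rfloor+1$. Then $\sum_ib_i\le2m$, so there are at most $4^m$ possibilities for $b$. Let $\beta$ be as in Definition~\ref{def:sketch}. Let $\widehat P_i^{(l)}$ be the estimate for $\delta=2^{-l}$, and put $\widehat P_i^{(0)}=0$. For $1\le l\le L$ set
\[
k_l=l^2\ \text{ if }a<2,\qquad k_l=L\ \text{ if }a=2,\qquad k_l=(L-l+1)^2\ \text{ if }a>2.
\]
In each case $\sum_l1/k_l\le2$. For each $l$, draw $4^{L-l}k_l$ independent copies of $\cY$. Encode each copy at the accuracies $2^{-l}$ and $2^{-l+1}$, omitting the latter when $l=1$. The expected total length is
\[
O\Big(N\sum_{l=1}^L4^{L-l}k_l\,2^{al}\,l\Big)=O(M(L))=O(m).
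\]

Average $\widehat P_i^{(l)}-\widehat P_i^{(l-1)}$ over the copies drawn for $l$, and let $Y_i$ be the sum of these averages over $l$. Then $\E Y_i=\E\widehat P_i^{(L)}$. Adding the squared bias and the variances gives
\[
\sum_i\beta_i\,\E(Y_i-\E P_i)^2\lesssim m\Big(4^{-L}+\sum_l\frac{4^{-l}}{4^{L-l}k_l}\Big)\lesssim4^{-L}m.
\]
By \eqref{eq:poisson}, $\E P_i=H(v_i/\beta_i)$, where $H(u)=\int_0^1(1-e^{-u/\tau^p})\,d\tau$. On $(0,1]$ we have $H'\ge\frac12e^{-2^p}$. Clip $Y_i$ to $[0,H(1)]$ and put $\widehat v_i=\beta_iH^{-1}(Y_i)$. Cauchy--Schwarz gives $\E\|\widehat v-v\|_1\lesssim2^{-L}m$.

By Markov's inequality, some outcome has length $O(m)$ and error $O(2^{-L}m)$. The vector $\widehat v$ is determined by $b$ and the message, so this proves the covering claim.

Now let $Q=\{z\in[-1,1]^m:|\ip{z,v}|\le\eta m\text{ for all }v\in T\}$. Its polar lies in the closure of $B_1^m+(T-T)/(\eta m)$, and is therefore covered by $e^{O(m)}$ translates of $3B_1^m$. Hence $\Vol(Q^\circ)\le e^{O(m)}/m!$, and Fact~\ref{fact:BM} gives $\Vol(Q)\ge e^{-O(m)}$. Fact~\ref{fact:RR} supplies a point $z\in O(1)\cdot Q\cap[-1,1]^m$. After a possible change of sign, at least $m/4$ of its entries equal $-1$. Taking $\mu$ to be a point mass shows that $z$ has error $O(\eta)$.
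\end{proof}

\section{Building Sparsifiers for $p<1$}\label{sec:small}

By Lemmas~\ref{lem:iterate} and~\ref{lem:sketch}, the following lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:small}
For $p<1$, every finite family of seminorms on $\R^n$ is $(O(n),1)$-sketchable.
\end{lemma}

\begin{proof}
Fix $\alpha$ with $p<\alpha<\min(1,2p)$, and put $k=2p/(\alpha-p)$. For $0<r<p$ and $q\ge2$, define $\gamma\in(0,r)$ by $1=\gamma/r+(1-\gamma)/q$. As $r\to p$ and $q\to\infty$, we have $\gamma\to p$. We can therefore fix $r$ and $q$, depending only on $p$, such that
\begin{equation}\label{eq:param}
k(1-\gamma/p+\gamma/q)+\gamma\le1.
\end{equation}

\emph{Choosing the weights.} Given $b$, consider the vectors $\beta\ge b$ with $\sum_i\beta_i=2\sum_ib_i$, and put
\[
\pi_i=\frac{\beta_i}{\sum_j\beta_j},\qquad h_i=\beta_i^{-1/p}f_i,\qquad\|x\|_u=\Big(\sum_i\pi_ih_i(x)^u\Big)^{1/u}.
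\]
Choose $\beta$ to maximize $\int e^{-\|x\|_1}dx$, and let $Z$ have density proportional to $e^{-\|x\|_1}$. Holding $\sum_j\beta_j$ fixed in the definition of $\pi$, the derivative of the integral in $\beta_i$ is $\E h_i(Z)$ times a positive factor independent of $i$. So every index with $\beta_i>b_i$ maximizes $\E h_i(Z)$. These indices have $\pi$-mass at least $1/2$, and $\E\|Z\|_1\le n$ by Lemma~\ref{lem:shift}(1). Hence $\E h_i(Z)\le2n$ for all $i$. By Fact~\ref{fact:lc}(1), $\Pr[\|Z\|_q\le A_0n]\ge0.9$ for some constant $A_0$.

\emph{A quantizer.} Let $P$ be a subset of the unit ball of $\|\cdot\|_1$ with pairwise $\|\cdot\|_q$-distances greater than $t$. Lemma~\ref{lem:shift}(2), applied to $\Lambda P$ with $\Lambda=2A_0n/t$, gives $|P|\le e^\Lambda/0.9$. If $|P|\ge2$, this forces $\Lambda\ge1/2$. So $|P|\le e^{2\Lambda}$ in all cases.

We pass to $K=\{x:\|x\|_r\le1\}$ by interpolation, as in \cite{BLM89}. Diameters below are measured in $\|\cdot\|_q$. H\"older's inequality gives $\|x\|_1\le\|x\|_r^\gamma\|x\|_q^{1-\gamma}$. So a subset of $K$ of diameter at most $2t$ lies in a $\|\cdot\|_1$-ball of radius $O(t^{1-\gamma})$. It therefore splits into at most $\exp(O(nt^{-\gamma}))$ sets of diameter at most $t$. Applying this at the scales $2^jt$, from large $j$ down to $j=0$, we split $K$ into at most $\exp(A_1nt^{-\gamma})$ sets of diameter at most $t$. Here $A_1$ is a constant.

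Given $\eta>0$, define $\varrho$ by $A_1n(\varrho/\eta)^\gamma=\log2$. If $\|x\|_r<\varrho$, call $x$ \emph{null} and put $\widehat x=0$. The splitting of $\|x\|_rK$ into sets of diameter at most $\eta$ then has only one part, so $\|x\|_q\le\eta$. If $x$ is not null, encode in unary the least $j\ge0$ with $x\in2^j\varrho K$. Then encode the part containing $x$ in the splitting of $2^j\varrho K$, and let $\widehat x$ be a fixed point of that part. This takes $O(2^{j\gamma})=O(n(\|x\|_r/\eta)^\gamma)$ bits. In both cases $\|x-\widehat x\|_q\le\eta$.

\emph{The sketch.} Let $G=\lceil\delta^{-k}\rceil$ and $\eta=\delta G^{-1/q}$. Assign each point of $\cY$ independently to one of $G$ groups, uniformly at random. Let $S_g$ be the sum of the points in group $g$, which converges absolutely because $p<1$. For each non-null $S_g$, send $g$ and the encoding of $S_g$. The decoder outputs $\widehat P_i=\min(1,\max_gh_i(\widehat S_g))$.

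Let $\Gamma_1<\Gamma_2<\cdots$ be the arrival times of a unit-rate Poisson process. The values of $h_i$ on one group, in decreasing order, are distributed as $(\mu(h_i^p)/G)^{1/p}\Gamma_j^{-1/p}$, where $\mu(h_i^p)\le1$. Let $W_{g,i}$ be the sum of these values with the largest omitted. Since $\alpha<1$ and $1<\alpha/p<2$,
\[
\E W_{g,i}^\alpha\le G^{-\alpha/p}\sum_{j\ge2}\E\Gamma_j^{-\alpha/p}\lesssim G^{-\alpha/p}.
\]
Also $\E\Gamma_1^{-r/p}<\infty$. Hence $\E h_i(S_g)^r\lesssim G^{-r/p}$, and Jensen's inequality gives $\E\|S_g\|_r^\gamma\lesssim G^{-\gamma/p}$. By \eqref{eq:param}, the expected message length is
\[
O\big(1+n\,G^{1-\gamma/p}\eta^{-\gamma}\log(2G)\big)=O(n\delta^{-1}\log(1/\delta)).
\]

By the triangle inequality,
\[
|\widehat P_i-P_i|\le\min\big(1,\max_gW_{g,i}\big)+\max_gh_i(S_g-\widehat S_g).
\]
The expected square of the first term is at most $\sum_g\E W_{g,i}^\alpha\lesssim G^{1-\alpha/p}\le\delta^2$. The $\pi$-average of the square of the second term is at most $(\sum_g\|S_g-\widehat S_g\|_q^q)^{2/q}\le G^{2/q}\eta^2=\delta^2$.
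\end{proof}

\section{The Lower Bound}\label{sec:lower}

We place many seminorms on each of many nearly disjoint sets of coordinates. An error-correcting code allows the seminorms on one set to be tested separately from all the others.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q$ be the power of two with $\sqrt n/2<q\le\sqrt n$, and index $q^2$ of the coordinates by $\mathbb F_q^2$. Choose $\lfloor q^{\max(p,1)}\rfloor$ polynomials of degree less than $\lceil p\rceil$, and call their graphs \emph{curves}. Each curve $e$ has $q$ points, and we identify $\R^e$ with $\R^q$. Distinct curves share at most $\lceil p\rceil-1\le q/2$ points, and they are disjoint if $p\le1$. Thus
\begin{equation}\label{eq:design}
\sum_{e'\ne e}|e\cap e'|^p\le p^pq^p.
\end{equation}

Let $J$ be a power of two with $4\le J\le e^{q/100}$, and put $k=\lceil q/50\rceil$ and $K=kJ$. Cubic polynomials over $\mathbb F_J$ give a $4$-wise independent uniform sign vector $\xi\in\{\pm1\}^J$ that takes at most $J^4$ values. Let $\Omega\subseteq\{\pm1\}^K$ consist of all vectors $(\pm\xi,\dots,\pm\xi)$ with $k$ blocks, as $\xi$ ranges over these values. Then $\Omega=-\Omega$, and $|\Omega|\le2^kJ^4\le e^{q/16}$ for large $q$.

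For $u\in\R^J$, comparing the second and fourth moments gives $\E|\ip{u,\xi}|\ge\|u\|_2/\sqrt3\ge\|u\|_1/\sqrt{3J}$. Summing over the blocks yields
\begin{equation}\label{eq:patterns}
\max_{\omega\in\Omega}\ip{v,\omega}\ge\|v\|_1/\sqrt{3J}\qquad\text{for all }v\in\R^K.
\end{equation}
Choose $y_\omega\in\{\pm1\}^q$ for $\omega\in\Omega$ so that $|\ip{y_\omega,y_{\omega'}}|\le q/2$ whenever $\omega\ne\omega'$. A random choice succeeds with positive probability, since each pair fails with probability at most $2e^{-q/8}$.

For $u\in\R^q$, let $\|u\|_*$ be the sum of the $q/2$ largest values $|u_j|$. For each curve $e$ and each $i\in[K]$, define the seminorm
\[
f_{e,i}(x)=\max\Big(\|x|_e\|_*,\ \max_{\omega\in\Omega:\ \omega_i=1}|\ip{y_\omega,x|_e}|\Big).
\]
Fix a curve $e$, and let $x^\omega$ equal $y_\omega$ on $e$ and zero elsewhere. Then $f_{e,i}(x^\omega)$ equals $q$ if $\omega_i=1$ and $q/2$ if $\omega_i=-1$. For $e'\ne e$ we have $f_{e',i}(x^\omega)=|e\cap e'|$, which does not depend on $\omega$. By \eqref{eq:design}, the sum of the $p$-th powers of all the seminorms at $x^\omega$ is at most $(1+p^p)Kq^p$.

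Let $\lambda$ be an $\eps$-sparsifier, and put $v_i=\lambda_{e,i}-1$. Subtract its errors at $x^\omega$ and $x^{-\omega}$. The other curves cancel, leaving
\[
(1-2^{-p})\,q^p\ip{v,\omega}\le2\eps(1+p^p)Kq^p\qquad\text{for all }\omega\in\Omega.
\]
If at least half of the weights on $e$ vanish, then $\|v\|_1\ge K/2$. In that case \eqref{eq:patterns} gives $\eps\ge c_0/\sqrt J$, where $c_0=(1-2^{-p})/(4\sqrt3(1+p^p))$.

Take $\eps_p=c_0/3$, and let $J$ be the largest power of two strictly below $c_0^2/\eps^2$. This choice is admissible in the stated range of $\eps$. Every curve must then retain more than $K/2$ terms, so the size of $\lambda$ is $\Omega(q^{1+\max(p,1)}/\eps^2)$.
\end{proof}

\section{Application to Hypergraph Sparsifiers}\label{sec:hyper}

In this section $p\ge1$ and $f_e=w_e^{1/p}\osc_e$. We delete hyperedges of zero weight. By Lemmas~\ref{lem:iterate} and~\ref{lem:sketch}, Theorem~\ref{thm:hyper} follows from the next statement.

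\begin{lemma}\label{lem:hyper}
For any weighted hypergraph on $n$ vertices, the family $(f_e)_e$ is $(O(n),p)$-sketchable.
\end{lemma}

Given $b$, we take $\beta=b$ and give the hyperedge $e$ the length $\ell_e=(b_e/w_e)^{1/p}$. We encode connected components separately, so assume that the hypergraph is connected. Let $d$ be the shortest-path metric on $V$ for these lengths. If $\mu(f_e^p)\le b_e$ for all $e$, Minkowski's inequality gives
\begin{equation}\label{eq:metric}
\|\osc_e\|_{L_p(\mu)}\le\ell_e,\qquad\|x_u-x_v\|_{L_p(\mu)}\le d(u,v).
\end{equation}
Our task is to estimate $P_e=\min(1,\max_{y\in\cY}\osc_e(y)/\ell_e)$.

\subsection{A Sparse System of Paths}

We use the emulator construction of Thorup and Zwick \cite{TZ06}, with rapidly decreasing sampling rates.

\begin{lemma}\label{lem:TZ}
There are sets $G_0,G_1,\dots$ of pairs of vertices, with loops allowed, such that $\sum_j2^{5pj^2}|G_j|\lesssim n$ and the following holds. Any $u,v\in V$ are joined by a path $u=u_0,u_1,\dots,u_k,v_k,\dots,v_1,v_0=v$. Its edges $u_ju_{j+1}$ and $v_jv_{j+1}$ belong to $G_j$ for $j<k$, and $u_kv_k$ belongs to $G_k$. Each edge taken from $G_j$ has length at most $3^jd(u,v)$.
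\end{lemma}

\begin{proof}
Let $V_0=V$, and put each vertex of $V_j$ into $V_{j+1}$ independently with probability $2^{-6p(2j+1)}$. Then $\E|V_j|=2^{-6pj^2}n$. For $u\in V_j$, list $V_j$ by increasing distance from $u$, breaking ties by a fixed order. Join $u$ in $G_j$ to every listed vertex up to and including the first member of $V_{j+1}$, or to the whole list if there is none. Then $\E|G_j|\le2^{-6pj^2+6p(2j+1)}n$. So some outcome satisfies the size bound and has $V_j$ eventually empty.

Given $u_j,v_j\in V_j$, stop if $u_jv_j\in G_j$. Otherwise each of the two has a $G_j$-neighbor in $V_{j+1}$ at distance at most $d(u_j,v_j)$. Call these neighbors $u_{j+1}$ and $v_{j+1}$. Then $d(u_{j+1},v_{j+1})\le3d(u_j,v_j)$, and the length bounds follow by induction.
\end{proof}

Fix these sets and one such path for each pair. They depend on $b$ but not on $\mu$.

\subsection{The Sketch}

For $j\ge0$ put
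\[
\tau_j=\delta\,8^{-j(j+1)},\qquad\nu_j=(3^j/\tau_j)^p,\qquad r_j=\lceil\log_2(4^j\nu_j^2/\delta^2)\rceil.
\]
Give each point of $\cY$ an independent infinite string of random bits as its label. The points whose labels begin with a given string of $r_j$ bits form a \emph{level-$j$ bucket}. Call a function $\xi:\cY\to\R$ \emph{$(i,\ell)$-separated} if, for every $j\ge i$, no level-$j$ bucket contains two points with $|\xi(y)|>\tau_j\ell$. This property is preserved when $\ell$ increases.

For a non-loop edge $g=uv$ of $G_i$, put $\xi_g(y)=y_u-y_v$ and $\ell_g=3^{-i}d(u,v)$. Call $g$ \emph{good} if $\xi_g$ is $(i,\ell_g)$-separated. Loops are always good and need no data. Call a hyperedge $e$ \emph{good} if $\osc_e$ is $(0,\ell_e)$-separated. By \eqref{eq:poisson} and \eqref{eq:metric}, in both definitions the number of points above the level-$j$ threshold is Poisson with mean at most $\nu_j$.

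For each $i$ and each non-loop edge $g\in G_i$, the message states whether $g$ is good. It also lists the points with $|\xi_g(y)|>\tau_i\ell_g$, giving the first $r_i$ bits of the label and the value $\xi_g(y)$ rounded to a multiple of $\tau_i\ell_g$. The expected number of values exceeding $2^h\tau_i\ell_g$ is at most $2^{-hp}\nu_i$. So the expected cost of $g$ is
\[
O(\nu_ir_i)=O\big(2^{5pi^2}\delta^{-p}\log(1/\delta)\big)\text{ bits}.
\]
By Lemma~\ref{lem:TZ}, the expected message length is $O(n\delta^{-p}\log(1/\delta))$, as required.

The decoding guarantee below is deterministic. This lets us maximize over all pairs in a hyperedge without a union bound.

\begin{lemma}\label{lem:decode}
Let $u,v\in e$, and suppose that every edge on their path is good. The decoder can compute a number $\widehat\Lambda_e(u,v)\ge0$ such that, if $e$ is good,
\[
\Big|\widehat\Lambda_e(u,v)-\max_{y\in\cY}|y_u-y_v|\Big|\le218\,\delta\ell_e.
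\]
\end{lemma}

\begin{proof}
Rescale so that $\ell_e=1$. Every edge $g$ on the path then has $\ell_g\le1$. Define the following functions on $\cY$:
\[
\Delta_j(y)=y_{u_j}-y_{v_j}\quad(j\le k),\qquad\xi_j(y)=y_{u_j}-y_{u_{j+1}},\quad\xi_j'(y)=y_{v_{j+1}}-y_{v_j}\quad(j<k).
\]
Put $\xi_k=\Delta_k$ and $\xi_k'=\Delta_{k+1}=0$. Then $\Delta_j=\Delta_{j+1}+\xi_j+\xi_j'$ for all $j\le k$.

Let $K_j=2j+3$. Let $H_j$ be the set of points at which at least one of the $K_j$ functions $\Delta_0,\xi_0,\xi_0',\dots,\xi_j,\xi_j'$ exceeds $\tau_j$ in absolute value. The sets $H_j$ increase with $j$. Since $e$ and the path edges are good, each level-$j$ bucket contains at most $K_j$ points of $H_j$. Outside $H_j$ we have $|\Delta_{j+1}|\le K_j\tau_j$.

For a level-$j$ bucket $S$, put $D_j(S)=\sum_{y\in S\cap H_j}\Delta_j(y)$. By downward induction on $j$, we compute an estimate $\widehat D_j(S)$ of $D_j(S)$ with error at most $E_j:=8K_j^3\tau_j$.

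The message lists at most one value of $\xi_j$ in $S$. Call it $\widehat\xi_j(S)$, and put $\widehat\xi_j(S)=0$ if there is none. All unlisted values are at most $\tau_j$ in absolute value, so
\[
\Big|\widehat\xi_j(S)-\sum_{y\in S\cap H_j}\xi_j(y)\Big|\le(K_j+2)\tau_j\le2K_j\tau_j.
\]
The same holds for $\xi_j'$. For $j=k$ we may therefore take $\widehat D_k=\widehat\xi_k$.

Let $j<k$. For a level-$(j+1)$ bucket $S'\subseteq S$, put $U(S')=\sum_{y\in S'\cap H_j}\Delta_{j+1}(y)$. The set $S'\cap(H_{j+1}\setminus H_j)$ has at most $K_{j+1}$ points, and $|\Delta_{j+1}|\le K_j\tau_j$ on it. Thus
\[
|\widehat D_{j+1}(S')-U(S')|\le\theta_j:=E_{j+1}+K_jK_{j+1}\tau_j.
\]
Define
\[
\widehat D_j(S)=\widehat\xi_j(S)+\widehat\xi_j'(S)+\sum_{S'\subseteq S:\ |\widehat D_{j+1}(S')|>\theta_j}\widehat D_{j+1}(S').
\]
A bucket with $U(S')=0$ is omitted from the sum and causes no error. At most $K_j$ buckets have $U(S')\ne0$, and each causes error at most $2\theta_j$. The total error is at most $4K_j\tau_j+2K_j\theta_j$. This is at most $E_j$, because $K_j\ge3$, $K_{j+1}\le\frac53K_j$ and $\tau_{j+1}=64^{-j-1}\tau_j\le\tau_j/(20K_j)$.

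Finally, a level-$0$ bucket contains at most three points of $H_0$, and at most one point with $|\Delta_0|>\delta$. Hence $\max_S|D_0(S)|$ is within $2\delta$ of $\max_y|\Delta_0(y)|$. Since $E_0=216\delta$, we can take $\widehat\Lambda_e(u,v)=\max_S|\widehat D_0(S)|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hyper}]
Let $\widehat P_e$ be the maximum of $\min(1,\widehat\Lambda_e(u,v)/\ell_e)$ over the pairs $u,v\in e$ whose path edges are all good. Put $\widehat P_e=0$ if there is no such pair. If $\mu(\osc_e^p)=0$, then $e$ is good and $P_e=0$, so $|\widehat P_e-P_e|\le218\delta$.

Otherwise, let $y^*$ be the point of $\cY$ that maximizes $\osc_e$, and let $u,v\in e$ be a pair attaining $\osc_e(y^*)$. If $e$ and all edges on the path of this one pair are good, Lemma~\ref{lem:decode} again gives $|\widehat P_e-P_e|\le218\delta$.

Condition on $y^*$, which determines the path. The other points form a Poisson process whose intensity is the original one restricted to $\{y:\osc_e(y)<\osc_e(y^*)\}$. So for $e$, and for each edge on the path, the number of points above the level-$j$ threshold is dominated by $1+\mathrm{Poisson}(\nu_j)$. These points form at most $2\nu_j^2$ pairs in expectation. An edge from $G_i$ therefore fails to be good with probability at most
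\[
\sum_{j\ge i}2\nu_j^22^{-r_j}\le3\cdot4^{-i}\delta^2.
\]
The same bound with $i=0$ holds for $e$. The path has at most two edges from each $G_i$, so the total failure probability is $O(\delta^2)$. Since $P_e$ and $\widehat P_e$ lie in $[0,1]$, we conclude that $\E(\widehat P_e-P_e)^2\lesssim\delta^2$ for every $e$.
\end{proof}

\end{document}
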